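\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\nnpar}[1]{\vskip 10pt \noindent {\scshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\ddc}{\mathrm{dd}^{c}}

\begin{document}

\title[Hodge--Riemann relations in positive characteristic]{A polarized Weil cohomology in positive characteristic and Hodge theory at the finite places}
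\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, over any algebraically closed field, a Weil cohomology with complex coefficients that satisfies the Hodge--Riemann bilinear relations on all primitive classes, algebraic or not. Over $\overline{\mathbb{F}}_p$ it takes values in Kottwitz's category for the real place, as in the archimedean part of a conjecture of Scholze. We then apply it to the semistable fibers of an arithmetic variety. Without assuming the standard conjectures, we obtain harmonic forms, Green currents, a local Hodge index theorem in every codimension, and the monodromy--weight property for this cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to provide the finite places of an arithmetic variety with the positivity that Hodge theory gives at the infinite places.

Arithmetic intersection theory relies on the Hodge theory of the complex fiber. In Burgos Gil's study of tempered Deligne cohomology \cite{Bu}, for instance, Hodge theory makes the duality between forms and currents perfect on a projective manifold, and it enters the comparison of the different covariant arithmetic Chow groups. Bloch, Gillet and Soul\'e \cite{BGS1} introduced forms, currents and an operator $\ddc$ for a finite place. There the theory of harmonic forms has remained conditional. In \cite{BGS2}, \cite{Ku2} and \cite{Zh} it is deduced from Grothendieck's standard conjectures \cite{Gr} for the strata of the special fiber. What is missing is an analogue in characteristic $p$ of the Hodge--Riemann relations. Our main result is such an analogue.

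Let $k$ be an algebraically closed field and let $\ell$ be a prime invertible in $k$.

\begin{theorem}\label{thm:A}
There is a Weil cohomology $H_\infty$ with coefficients in $\CC$ for smooth projective varieties over $k$, together with antilinear automorphisms $J$ of the graded rings $H_\infty^{*}(X)$, with the following properties.
\begin{enumerate}
\item[(i)] $J$ commutes with inverse and direct images and fixes the classes of algebraic cycles. Moreover $J^2=(-1)^i$ on $H^i_\infty(X)$.
\item[(ii)] $H_\infty$ satisfies the weak and hard Lefschetz theorems and has the same Betti numbers as $\ell$-adic cohomology. A cycle whose $\ell$-adic class is zero has class zero in $H_\infty$.
\item[(iii)] Let $L$ be an ample class on a connected $X$ of dimension $n$. If $i\le n$ and $x\in H_\infty^i(X)$ is a nonzero class with $L^{n-i+1}x=0$, then
\[
(-1)^{i(i+1)/2}\int_X L^{n-i}\,x\cdot Jx>0 .
\]
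\end{enumerate}
\end{theorem}

For a complex variety, the role of $J$ is played by complex conjugation composed with the Weil operator. Graded complex vector spaces with an antilinear $J$ such that $J^2=(-1)^i$ form Kottwitz's category $\mathrm{Kt}_{\RR}$. The existence of a $\mathrm{Kt}_{\RR}$-valued Weil cohomology over $\overline{\mathbb{F}}_p$ is the archimedean part of a conjecture of Scholze \cite[\S 9]{Sc}. Theorem \ref{thm:A} gives one on smooth projective varieties. It also shows that the standard conjecture of Hodge type holds for $H_\infty$, and that Frobenius acts semisimply on it.

In positive characteristic, the standard conjecture of Hodge type is classical for surfaces. In higher dimension it has been studied for special varieties, such as abelian fourfolds \cite{Anc} and squares of K3 surfaces \cite{IIK}. Milne \cite{Mi} reduced the case of abelian varieties to the Hodge conjecture for CM abelian varieties, a proof of which is given in the recent preprint \cite{OA}. These arguments compare with characteristic zero. We lift nothing to characteristic zero, and the only deep geometric input is Deligne's hard Lefschetz theorem \cite{De}.

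The second result is a Hodge theory for a projective strictly semistable scheme over a discrete valuation ring (theorems \ref{thm:hodge} and \ref{thm:mono}). The following consequence can be stated without $H_\infty$.

\begin{theorem}[Local Hodge index theorem]\label{thm:B}
Let $\mathcal X$ be a projective strictly semistable scheme of relative dimension $n$ over a discrete valuation ring with residue field $k$, and let $L$ be a relatively ample class. Let $z$ be a cycle of codimension $q\le (n+1)/2$ supported on the special fiber. If $L^{n+2-2q}\cdot z$ restricts to zero in the $\ell$-adic cohomology of each component of the special fiber, then
\[
(-1)^q\deg\big(L^{n+1-2q}\cdot z\cdot z\big)\ge 0 .
\]
\end{theorem}

The case $q=1$ is Zariski's lemma and its extension to higher dimension (see \cite{YZ}). The archimedean counterpart in every codimension is due to K\"unnemann \cite{Ku1}.

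The proof of theorem \ref{thm:A} has three steps. First, hard Lefschetz on hyperplane sections of products shows that certain eigenvalues of ratios of Lefschetz operators form a semifield that does not contain zero. Hence the ring they generate has a real point. Second, a version of this argument with matrix coefficients gives positivity, at this real point, for all the motivated correspondences of Andr\'e \cite{And}. Third, the theorem of Doplicher and Roberts \cite{DR} turns this positivity into a cohomology theory.

Several tools are borrowed. The operators $[\Lambda,D]$ of \S\ref{sec:T} belong to the Lie algebra of Looijenga and Lunts \cite{LL}. The real point is obtained by the argument of Krivine \cite{Kr}. Proposition \ref{prop:lin} uses the linearization trick of random matrix theory \cite{HT}, \cite{Ande}. The idea of building a Weil cohomology from a semisimple category of motives appears in \cite{AK}.

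We do not prove the standard conjectures for $\ell$-adic cohomology itself. The construction of $H_\infty$ involves choices, and we do not exclude that a cycle has class zero in $H_\infty$ and nonzero $\ell$-adic class. For the same reason, theorem \ref{thm:mono} does not give the $\ell$-adic monodromy--weight conjecture. Theorem \ref{thm:B} concerns only vertical cycles.

\section{Lefschetz operators and positivity}

By a variety we mean a smooth projective connected variety over $k$. We put $F=\overline{\QQ}_\ell$, we trivialize the Tate twist, and we write $H^i(X)=H^i(X,F)$ and $H(X)=\bigoplus_i H^i(X)$. Algebraic classes, divisor classes and ample classes have rational coefficients. A class and the operator of multiplication by it are denoted by the same letter.

\subsection{Lefschetz systems}\

\nnpar{The star operator.} Let $(X,L)$ be a polarized variety of dimension $n$. Let $h$ be the operator equal to $i-n$ on $H^i(X)$. We call $i-n$ the \emph{weight}. By hard Lefschetz there is a unique operator $\Lambda=\Lambda_L$ of degree $-2$ with $[L,\Lambda]=h$, and $H(X)$ is an $\slt$-module. As in \cite{Kl} and \cite{And}, for $x\in H^i(X)$ primitive and $r=n-i$ we put
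\[
*L^jx=(-1)^{i(i+1)/2}\frac{j!}{(r-j)!}\,L^{r-j}x .
\]
On $H^d(X)$ we have $*=(-1)^{d(d+1)/2}w$, where $w=e^{L}e^{-\Lambda}e^{L}$ is the Weyl element. Thus $*$ is a rational polynomial in $L$ and $\Lambda$. It satisfies $*^2=1$ and $*L*=\Lambda$. The form
\[
\beta(x,y)=\int_X x\cdot *y
\]
is nondegenerate and $(-1)^d$-symmetric on $H^d(X)$, and the Lefschetz decomposition is orthogonal for it.

A product of polarized varieties is polarized by the sum of the polarizations. Then $w=w\otimes w$, the Koszul signs cancel, and
\begin{equation}\label{eq:prod}
\beta(x\otimes x',y\otimes y')=\beta(x,y)\,\beta(x',y').
\end{equation}

For a map $f\colon H(X)\to H(Y)$ that preserves parity, we denote by $f^t$ its transpose for Poincar\'e duality and by $f^\dagger=*f^t*$ its adjoint for $\beta$. For instance $L^\dagger=\Lambda$. Let $K_f\in H(X\times Y)$ be the kernel of $f$. If $K_f=a\otimes b$, then $f(x)=\beta(x,*a)\,b$ and $f^\dagger(y)=\beta(b,y)\,{*a}$. Since $\beta(*a,*a')=\beta(a,a')$, we get
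\begin{equation}\label{eq:HS}
\tr(f^\dagger g)=\beta(K_f,K_g).
\end{equation}
Throughout, $\tr$ is the ordinary trace, with no signs.

\nnpar{Hyperplane sections and products.}

\begin{definition}
Let $X$ be a variety of dimension $n$ and let $c\ge1$. A \emph{Lefschetz system of depth $c$} on $X$ consists of a $\QQ$-vector space $\mathfrak a$ of divisor classes containing an ample class, and of $F$-subspaces $U\subset H^{n-c}(X)$ and $U'\subset H^{n+c}(X)$ of the same positive dimension, such that
\[
\mathfrak a^c\,U\subset U',\qquad \mathfrak a\,U'=0 .
\]
\end{definition}

In depth one, every ample class of $\mathfrak a$ gives an isomorphism $U\to U'$, by hard Lefschetz.

Systems of depths $c_1,c_2$ on $X_1,X_2$ have a product $(\mathfrak a_1+\mathfrak a_2,U_1\otimes U_2,U_1'\otimes U_2')$, of depth $c_1+c_2$ on $X_1\times X_2$. When a product of $c_1+c_2$ classes is expanded and applied to $U_1\otimes U_2$, only the terms with exactly $c_1$ factors in $\mathfrak a_1$ survive. On $\PP^c$ we use the system of depth $c$ with $U=H^0(\PP^c)$.

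\begin{lemma}\label{lem:cut}
Let $(\mathfrak a,U,U')$ be a system of depth $c$ and let $A_1,\dots,A_{c-1}\in\mathfrak a$ be ample. There is a system of depth one on a subvariety $Y$, with spaces isomorphic to $U$ and $U'$, in which $D|_Y$ acts as $DA_1\cdots A_{c-1}$ for every $D\in\mathfrak a$.
\end{lemma}

\begin{proof}
Let $\iota\colon Y\to X$ be a smooth complete intersection of very ample multiples of the $A_j$. It is connected of dimension $n-c+1\ge 1$. By weak Lefschetz, $\iota^*$ is injective on $H^{n-c}(X)$, and $\iota_*\colon H^j(Y)\to H^{j+2c-2}(X)$ is bijective for $j>\dim Y$. We take the spaces $\iota^*U$ and $\iota_*^{-1}U'$. The assertions follow from the projection formula, since $\iota_*\iota^*$ is a positive rational multiple of $A_1\cdots A_{c-1}$.
\end{proof}

We refer to this operation as \emph{cutting} by $A_1,\dots,A_{c-1}$.

\nnpar{A ring with a real point.} Let $\mathcal S\subset F$ be the set of all $\lambda$ for which there exist a system of depth one with $U=Fu$, on some variety, and ample classes $A,A'\in\mathfrak a$ with $A'u=\lambda Au$.

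\begin{proposition}\label{prop:semifield}
The set $\mathcal S$ contains $\QQ_{>0}$, does not contain $0$, and is closed under sums, products and quotients. If $\lambda\in\mathcal S$, then $N-\lambda\in\mathcal S$ for all large integers $N$.
\end{proposition}

\begin{proof}
The positive rationals come from $\PP^1$, and $0\notin\mathcal S$ by hard Lefschetz. The last assertion holds because $NA-A'$ is ample for large $N$.

Let $A'u=\lambda Au$ and $B'v=\mu Bv$ in two systems. Cut their product by $A+B$, and use the bases $u\otimes v$ and $Au\otimes Bv$. In the resulting system the classes $A,B,A',B'$ act as $1,1,\lambda,\mu$. For small rational $\delta>0$, the classes
\[
\tfrac12(A+B),\qquad A'+B',\qquad A'-\delta A+\delta B,\qquad B'-\delta B+\delta A
\]
are ample. They act as $1$, $\lambda+\mu$, $\lambda$ and $\mu$. Hence $\lambda+\mu$ and $\lambda/\mu$ belong to $\mathcal S$. Finally $\lambda\mu=\lambda/(1/\mu)$.
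\end{proof}

Therefore $R=\mathcal S-\mathcal S$ is a $\QQ$-subalgebra of $F$.

\begin{corollary}
There is a ring homomorphism $\varphi\colon R\to\RR$.
\end{corollary}

\begin{proof}
The cone $\mathcal S\cup\{0\}$ orders $R$ and induces the usual order on $\QQ$. Every element of $R$ lies between two rational numbers. By the Hahn--Banach theorem there are $\QQ$-linear maps $R\to\RR$ that are nonnegative on $\mathcal S$ and send $1$ to $1$. They form a compact convex subset of $\RR^R$. Let $\varphi$ be an extreme point.

If $s$ and $1-s$ are in $\mathcal S$, then $\varphi$ is the sum of the nonnegative functionals $x\mapsto\varphi(sx)$ and $x\mapsto\varphi((1-s)x)$. By extremality, $\varphi(sx)=\varphi(s)\varphi(x)$. Such elements $s$ span $R$.
\end{proof}

We fix $\varphi$ from now on and we write $R_+=\{r\in R\mid\varphi(r)\ge0\}$.

\nnpar{Admissible families.}

\begin{definition}
A finite family $(T_j)$ of endomorphisms of an $F$-vector space is \emph{admissible} if the space can be identified with the space $U$ of a system of depth one, in such a way that $T_j=L^{-1}D_j$ with $L,D_j\in\mathfrak a$ and $L$ ample.
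\end{definition}

A family remains admissible if we add to it rational linear combinations of its members and of the identity.

\begin{lemma}\label{lem:eig}
The eigenvalues of an admissible operator belong to $R$.
\end{lemma}

\begin{proof}
If $Du=\lambda Lu$ with $u\ne0$, then $(\QQ L+\QQ D,Fu,FLu)$ is a system. Since $NL+D$ is ample for large $N$, we get $N+\lambda\in\mathcal S$.
\end{proof}

\begin{proposition}\label{prop:tensor}
If $(T_1,\dots,T_r)$ and $(S_1,\dots,S_r)$ are admissible families, then the operator $P=\sum_iT_i\otimes S_i$ is admissible.
\end{proposition}

\begin{proof}
Write $T_i=L^{-1}D_i$ on $X_1$ and $S_i=M^{-1}E_i$ on $X_2$. Put $m=4r$ and consider the product system on $X_1\times X_2\times\PP^1\times\PP^{m-2}$, which has depth $m+1$. Let $G,G'$ be the hyperplane classes of the last two factors. We identify the two spaces of the system by means of $LMGG'^{\,m-2}$.

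Choose a rational $\theta$ with $1<\theta<(6r-2)/(6r-4)$, and put $\theta_1=1$, $\theta_2=-\theta$. There are $m$ triples $\nu=(i,\sigma,s)$ with $1\le i\le r$, $\sigma=\pm1$ and $s\in\{1,2\}$. For each of them put
\[
C_\nu=(L+\sigma\varepsilon D_i)+(M+\sigma\varepsilon\theta_sE_i)+sG+G' .
\]
These classes are ample for small rational $\varepsilon>0$, and we cut by all of them. Write $a_\nu=1+\sigma\varepsilon T_i$, $b_\nu=1+\sigma\varepsilon\theta_sS_i$ and $s_\nu=s$, so that $\sum_\nu s_\nu=6r$. In the sums below, the terms linear in $\varepsilon$ cancel because of the sign $\sigma$.

After cutting, $L$ acts as $\sum_{\mu\ne\nu}s_\nu\,1\otimes b_\mu$ and $M$ acts as $\sum_{\mu\ne\nu}s_\nu\, a_\mu\otimes1$. Both are positive rational scalars. The class $G$ acts as
\[
\sum_{\mu\ne\nu}a_\mu\otimes b_\nu=m^2-\sum_\nu a_\nu\otimes b_\nu=m(m-1)+2\varepsilon^2(\theta-1)P .
\]
In the same way, $G'$ acts as
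\[
\sum_{\mu\ne\nu}(6r-s_\mu-s_\nu)\,a_\mu\otimes b_\nu=\kappa-2\varepsilon^2\big((6r-2)-\theta(6r-4)\big)P,
\]
where $\kappa$ is a positive integer.

The two coefficients of $P$ have opposite signs. Hence there are rational $x,y>0$ such that the ample class $L+M+xG+yG'$ acts as a positive rational scalar. Comparing $G$ with this class, we see that $P$ is admissible.
\end{proof}

\subsection{The operators $[\Lambda,D]$}\label{sec:T}\

\nnpar{Admissibility.} Exterior powers allow us to place any degree of $H(X)$ at the bottom of a Lefschetz system.

\begin{proposition}\label{prop:fermi}
Let $(X,L)$ be a polarized variety with $H^i(X)\neq0$, and let $D_1,\dots,D_r$ be divisor classes. The operators $[\Lambda,D_j]$ on $H^i(X)$ form an admissible family.
\end{proposition}

\begin{proof}
Let $V$ be the sum of the $H^d(X)$ with $d\equiv i \pmod 2$. Let $V_{<}$ be its part of degree less than $i$, and put $N=\dim V_<$. Consider $Z=X^{N+1}\times X^N\times\PP^1$, with its product polarization $\tilde L$ and the corresponding operator $\tilde\Lambda$. For a divisor class $D$ on $X$, let $\tilde D$ be the sum of its inverse images from the first $N+1$ factors, minus the sum of its inverse images from the next $N$ factors. Using ordinary alternating tensors, we form
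\[
\textstyle M=\bigwedge^{N+1}V\otimes\bigwedge^NV\otimes H(\PP^1)\subset H(Z).
\]
This graded subspace is stable under $\tilde L$, $\tilde\Lambda$ and $\tilde D$. Its part of lowest weight is
\[
U=(\det V_<\otimes H^i(X))\otimes\det V_<\otimes H^0(\PP^1)\cong H^i(X).
\]
Let $-c$ be this weight. Then $c\ge1$, because of the factor $\PP^1$. The part $U'$ of highest weight has weight $c$ and the same dimension. Thus we have a system of depth $c$, with $\mathfrak a$ spanned by $\tilde L$ and the $\tilde D_j$. We cut it $c-1$ times by $\tilde L$.

For $u\in U$, define $u'\in U$ by $\tilde L^{c-1}\tilde Du=\tilde L^cu'$. The vector $\tilde Du-\tilde Lu'$ has weight $2-c$ and is killed by $\tilde L^{c-1}$. So it is killed by $\tilde\Lambda$. Since $\tilde\Lambda U=0$, this gives
\[
cu'=\tilde\Lambda\tilde Lu'=[\tilde\Lambda,\tilde D]u .
\]
On $U$, the operator $[\tilde\Lambda,\tilde D]$ equals $(\tau+[\Lambda,D])-\tau$, where $\tau$ is the trace of $[\Lambda,D]$ on $V_<$. Hence the operators $c^{-1}[\Lambda,D_j]$ form an admissible family.
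\end{proof}

\begin{corollary}\label{cor:pencil}
Let $(T_1,\dots,T_r)$ be admissible and let $a_0,\dots,a_r$ be symmetric rational $m\times m$ matrices. The eigenvalues of $a_0\otimes1+\sum_ja_j\otimes T_j$ belong to $R$.
\end{corollary}

\begin{proof}
Let $E$ be an elliptic curve and let $x,y$ be a basis of $H^1(E)$ such that $xy$ is the class of the origin. Then $H(E^m)$ is the exterior algebra on the classes $x_i,y_i$. For a symmetric rational matrix $a$, the class $D_a=\sum a_{ij}x_iy_j$ is a divisor class. Indeed, when $a=vv^t$ with $v$ integral, it is the inverse image of $xy$ by $v\colon E^m\to E$.

For the polarization $\sum x_iy_i$ we have $\Lambda=\sum\partial_{y_i}\partial_{x_i}$. Hence $[\Lambda,D_a]$ acts on $H^1(E^m)=F^m\otimes H^1(E)$ as $(\tr(a)-a)\otimes1$. By proposition \ref{prop:fermi}, the family $(a_j\otimes1)$ is admissible. We conclude by proposition \ref{prop:tensor} and lemma \ref{lem:eig}.
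\end{proof}

\nnpar{Positive families.} For a polynomial $P$ with rational coefficients in noncommuting variables, let $P^\circ$ be the polynomial obtained by reversing each monomial. We say that a finite family $T=(T_j)$ of endomorphisms of a finite dimensional $F$-vector space is \emph{positive} if
\[
\tr\big(P^\circ(T)P(T)\big)\in R_+\qquad\text{for all }P.
\]

\begin{proposition}\label{prop:lin}
Every admissible family is positive.
\end{proposition}

\begin{proof}
Consider $\Phi(a)=\det(a_0\otimes1+\sum a_j\otimes T_j)$ as a polynomial in the entries of the symmetric matrices $a_j$. By corollary \ref{cor:pencil}, its values at rational points belong to $R$. By interpolation, so do its coefficients. Let $\Phi^\varphi$ be the real polynomial obtained by applying $\varphi$.

For rational $a$, the polynomial $z\mapsto\Phi(a_0-z,a_1,\dots,a_r)$ is, up to sign, a product of factors $z-\lambda$ with $\lambda\in R$. Hence $\Phi^\varphi(a_0-z,a_1,\dots,a_r)$ has only real roots. By continuity this holds for all real symmetric $a$. Replacing every $a_j$ by $g^ta_jg$ multiplies $\Phi^\varphi$ by a power of $\det g$. Therefore
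\begin{equation}\label{eq:roots}
z\longmapsto\Phi^\varphi(a_0-ze,a_1,\dots,a_r)
\end{equation}
has only real roots whenever $e$ is positive definite. By Hurwitz's theorem the same holds for positive semidefinite $e$, unless \eqref{eq:roots} is identically zero.

Every $P$ can be written as $u^t(1-N)^{-1}v$. Here $u,v$ are rational vectors and $N=\sum n_jx_j$, where the $x_j$ are the variables and the $n_j$ are strictly upper triangular rational matrices. For a monomial one places its letters on the superdiagonal, and for a sum one takes direct sums. If $N'=\sum n_j^tx_j$, then $P^\circ=v^t(1-N')^{-1}u$. Put
\[
A=\begin{pmatrix}0&1-N\\1-N'&0\end{pmatrix},\qquad
C=\begin{pmatrix}v&0\\0&u\end{pmatrix},\qquad\text{so that}\quad
C^tA^{-1}C=\begin{pmatrix}0&P^\circ\\P&0\end{pmatrix}.
\]
The pencil $A$ has symmetric rational coefficients. After substituting $T_j$ for $x_j$,
\[
\det(A-zCC^t)=\pm\det\big(1-z^2P^\circ(T)P(T)\big).
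\]
Thus $\det(1-z^2P^\circ(T)P(T))$ has coefficients in $R$, and its image under $\varphi$ has only real roots. This image is even and has constant term $1$, so it is a product of factors $1-z^2/z_i^2$ with $z_i$ real. The coefficient of $z^2$ gives the result.
\end{proof}

\nnpar{The Lefschetz decomposition.} We need one more operator, which separates the summands of the Lefschetz decomposition.

\begin{proposition}\label{prop:casimir}
Let $(X,L)$ be a polarized variety of dimension $n$ and let $D_1,\dots,D_r$ be divisor classes. The family $(\Lambda L,[\Lambda,D_1],\dots,[\Lambda,D_r])$ on $H^{n-1}(X)$ is positive.
\end{proposition}

\begin{proof}
We may assume that $L=c_1(\mathcal L)$. Let $W=\PP(\mathcal O\oplus\mathcal L^{2})$. For rational $0<s<1$, put $\xi=s\,(c_1(\mathcal O(1))-L)$ and $t=s^2$. Then $L+\xi$ is ample on $W$, we have $\xi^2=tL^2$, and $H(W)=H(X)\oplus H(X)\xi$.

Define $H(X)$-linear operators by $e(1)=\xi$, $f(\xi)=1$, $e(\xi)=f(1)=0$, and put $\eta=[e,f]$. In these coordinates the weight operator of $W$ is $h+\eta$, and its Lefschetz operator is
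\[
L_t=L+e+tL^2f .
\]
Choose a basis of $H(X)$ adapted to the Lefschetz decomposition, so that $L$ and $\Lambda$ have rational matrices. Since $L_0$ satisfies hard Lefschetz, the operator $\Lambda_t$ associated with $L_t$ has entries in the local ring $\QQ[t]_{(t)}$, and $\Lambda_0=\Lambda+f$.

We compute $\Lambda_t$ to first order. Put $u_2=L^2$ and $u_{j-1}=[u_j,\Lambda]$. Then
\[
[L,u_0]=-6u_1,\qquad[L,u_{-1}]=-6u_0,\qquad[L,u_{-2}]=-4u_{-1},
\]
and $u_0=2h^2-2(L\Lambda+\Lambda L)$. If $\Lambda_t=\Lambda_0+t\Lambda'+O(t^2)$, then $\Lambda'$ is the unique solution of degree $-2$ of $[L+e,\Lambda']=-u_1f$. Using the relations above and $[e,\eta]=-2e$, one checks that
\[
\Lambda'=\tfrac16u_0f+\tfrac1{36}u_{-1}\eta-\tfrac1{72}u_{-2}e .
\]
Consequently
\[
\Theta_t:=[\Lambda_t,L]=-h+t\big(u_1f+\tfrac16u_0\eta-\tfrac1{18}u_{-1}e\big)+O(t^2).
\]
We restrict to $H^{n+1}(W)=H^{n+1}(X)\oplus H^{n-1}(X)\xi$. There $-h=\eta$, and $\eta$ anticommutes with $e$ and $f$. Hence
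\[
\Theta_0=\eta,\qquad \Omega_t:=t^{-1}(\Theta_t^2-1)=\tfrac13u_0+O(t).
\]

By propositions \ref{prop:fermi} and \ref{prop:lin}, the family $(\Theta_t,[\Lambda_t,D_j])$ is positive for $t=s^2$. It remains positive when we add $\Omega_t$, which is a rational polynomial in $\Theta_t$. For a fixed $P$, the trace of $P^\circ P$ on this larger family has the form $g(t)/d(t)$, with $g\in F[t]$, $d\in\QQ[t]$ and $d(0)\ne0$. Interpolation gives $g\in R[t]$. Applying $\varphi$ and letting $s$ tend to $0$, we see that the family is also positive at $t=0$.

At $t=0$ all the operators preserve the two summands, and $(1+\Theta_0)/2$ is the projector onto $H^{n-1}(X)\xi$. Replacing $P$ by $P\cdot(1+\Theta_0)/2$, we find that $(u_0,[\Lambda,D_j])$ is positive on $H^{n-1}(X)$. On this space $u_0=4-4\Lambda L$.
\end{proof}

\subsection{Motivated correspondences}\

\nnpar{Classes generated by divisors.} For a polarized variety $X$, let $\mathcal A(X)$ be the $\QQ$-algebra of operators generated by $\Lambda$ and the divisor classes. Let $\mathcal B(X)$ be the one generated by $\Lambda$ and all the algebraic classes.

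\begin{lemma}\label{lem:div}
If $n=\dim X$ is odd, then $\beta(x,x)\in R_+$ for every $x\in\mathcal A(X)\cdot1$.
\end{lemma}

\begin{proof}
Write $n=2m+1$. For a divisor class $D$ put $T=[\Lambda,D]$. Since $[L,D]=0$, the operator $D$ is a highest weight vector of weight $2$ in $\operatorname{End}H(X)$. Hence $[L,T]=2D$ and $*T*=-T$. Since also $T^t=-T$, we have $T^\dagger=T$. The operator $\Lambda L$ is self-adjoint too. Let $\mathcal A_0$ be the $\QQ$-algebra generated on $H^{n-1}(X)$ by $\Lambda L$ and all the operators $T$. By proposition \ref{prop:casimir}, $\tr(a^\dagger a)\in R_+$ for $a\in\mathcal A_0$.

On the weight $-1$ line of the irreducible $\slt$-module of dimension $2j$, the operator $\Lambda L$ equals $j^2$. As $H^0(X)$ is a line, the orthogonal projector $\pi$ onto $FL^m$ is a rational polynomial in $\Lambda L$. Therefore, for $y=aL^m$ with $a\in\mathcal A_0$,
\[
\beta(y,y)=\beta(L^m,L^m)\,\tr\big((a\pi)^\dagger a\pi\big)\in R_+,
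\]
because $\beta(L^m,L^m)\in\QQ_{>0}$.

Let $M$ be the $\slt(\QQ)$-module generated by $\mathcal A_0L^m$, and let $M_j$ be its part of weight $j$. Only odd weights occur. Since $\mathcal A_0L^m$ is stable under $\Lambda L$, it equals $M_{-1}$. Every element of $M$ is an orthogonal sum of vectors $L^jy$ and $\Lambda^jy$, with $y\in M_{-1}$ an eigenvector of $\Lambda L$. Since $L^\dagger=\Lambda$, we get $\beta(x,x)\in R_+$ for all $x\in M$.

We have $1\in M$, so it remains to see that $DM\subset M$. The operator $T$ preserves $M_{-1}$, and hence also $M_1=*M_{-1}$. Thus $2D=[L,T]$ maps $M_{-1}$ into $M$. The same follows for $M_{2j-1}=L^jM_{-1}$. If $x\in M_{-2j-1}$ with $j\ge1$, then $L^jDx=DL^jx\in M$. The vector $Dx$ has weight $1-2j$, and $L^j$ is injective in that weight on the locally finite module $H(X)/M$. So $Dx\in M$.
\end{proof}

\nnpar{Finite covers.} The next lemma is a form of the splitting principle. It is proved by the usual slicing argument.

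\begin{lemma}\label{lem:cover}
Given finitely many algebraic classes on $X$, there is a finite surjective morphism of varieties $\pi\colon X'\to X$ such that their inverse images are rational polynomials in divisor classes.
\end{lemma}

\begin{proof}
The Chern character identifies $K_0(X)_\QQ$ with $\mathrm{CH}^*(X)_\QQ$. Hence the conclusion holds, except for finiteness, on an iterated flag bundle $P\to X$.

Suppose that $P$ is a variety and that all fibers of $P\to X$ have pure dimension $e\ge1$. Embed $P$ in a projective space. Containing a given component of a fiber imposes at least $d+1$ conditions on hypersurfaces of degree $d$. So, for $d\ge\max(1,\dim X)$, a general hypersurface contains no component of any fiber. By Bertini's theorem it cuts out a smooth subvariety. Any connected component of it surjects onto $X$, with fibers of pure dimension $e-1$. We repeat until $e=0$.
\end{proof}

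The class $\pi^*L$ is ample. The map $\pi^*$ commutes with $L$ and $h$, hence with $\Lambda$, and it multiplies $\beta$ by $\deg\pi$. Thus lemmas \ref{lem:div} and \ref{lem:cover} give
\begin{equation}\label{eq:B}
\beta(x,x)\in R_+\qquad\text{for }x\in\mathcal B(X)\cdot1,\ \dim X\text{ odd}.
\end{equation}

\nnpar{The positivity theorem.} By \emph{motivated correspondences} we mean the smallest collection of $\QQ$-subspaces $\mathrm{Mot}(X,Y)\subset\operatorname{Hom}(H(X),H(Y))$ that contains the algebraic correspondences and the operators $\Lambda_L$, for all polarizations, and that is closed under composition and tensor product (cf. \cite{And}). It contains $*$ and the K\"unneth projectors. It is closed under transposition, because $\Lambda^t=\Lambda$, and therefore under $\dagger$.

\begin{theorem}\label{thm:pos}
Let $X,Y$ be polarized varieties and let $f,g\in\mathrm{Mot}(X,Y)$. Then $\tr(f^\dagger g)\in R$ and $\varphi(\tr(f^\dagger f))\ge0$.
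\end{theorem}

\begin{proof}
We call a class on a variety $V$ \emph{elementary} if it has the form $\sum_j\Gamma_j(b_j\alpha_j)$, where
\begin{itemize}
\item the $\alpha_j$ are algebraic classes on a product $Z$ of polarized varieties $(Z_i,L_i)$;
\item the $b_j$ are rational polynomials in the operators $\Lambda_i$ of the factors;
\item the $\Gamma_j$ are algebraic correspondences from $Z$ to $V$.
\end{itemize}
Adding factors to $Z$ does no harm. So elementary classes are closed under sums, exterior products and algebraic correspondences.

The kernel of an algebraic correspondence is elementary. So is the kernel of $\Lambda_L$, which is obtained by applying $1\otimes\Lambda_L$ to the diagonal. The kernel of a composition or of a tensor product is the image of the exterior product of the kernels under an algebraic correspondence. Hence $K_f$ is elementary for every motivated $f$. By \eqref{eq:HS} and polarization, it suffices to prove that $\beta(x,x)\in R_+$ for every elementary class $x$ on a polarized variety $V$.

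Adding a factor $\PP^1$ to $Z$ if necessary, we assume that $V\times Z$ has odd dimension. Let $\Lambda$ be the operator of its product polarization. The operators $h_i=[L_i,\Lambda]$ and $\Lambda_i=-\frac12[h_i,\Lambda]$ belong to $\mathcal B(V\times Z)$. Thus $x=\mathrm{pr}_{V*}(y)$ with $y\in\mathcal B(V\times Z)\cdot1$.

The component of $y$ in $H(V)\otimes H^{2\dim Z}(Z)$ is $x\otimes[\mathrm{pt}]$. It is obtained from $y$ by a rational polynomial in $\sum_i h_i$, so it also lies in $\mathcal B(V\times Z)\cdot1$. By \eqref{eq:B} and \eqref{eq:prod}, $\beta(x,x)\,\beta([\mathrm{pt}],[\mathrm{pt}])\in R_+$. The second factor is a positive rational number.
\end{proof}

\section{The cohomology $H_\infty$}

We use the following form of the theorem of Doplicher and Roberts (\cite{DR}, see also \cite{Mu}). Let $\mathcal C$ be an essentially small rigid symmetric tensor $C^*$-category with direct sums, subobjects and $\operatorname{End}(\mathbf 1)=\CC$. Assume that $\mathcal C$ is even. This means that the dimension of every nonzero object, computed with the symmetry, is positive. Then there is a faithful unitary symmetric tensor functor from $\mathcal C$ to finite dimensional Hilbert spaces.

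\begin{proof}[Proof of theorem \ref{thm:A}]
\emph{The category.} For polarized varieties $X,Y$, theorem \ref{thm:pos} gives a positive semidefinite form $\varphi\tr(f^\dagger g)$ on $\mathrm{Mot}(X,Y)\otimes_\QQ\RR$. Let $\mathcal C_\RR(X,Y)$ be the quotient by its radical. It is finite dimensional, because all Gram determinants of size larger than $\dim H(X\times Y)$ vanish in $R$.

By the cyclicity of the trace, the radicals are stable under $\dagger$ and under composition on either side. By \eqref{eq:prod}, $(f\otimes g)^\dagger=f^\dagger\otimes g^\dagger$. So the norm of a tensor product is the product of the norms, and the radicals form a tensor ideal. We obtain an $\RR$-linear tensor category $\mathcal C_\RR$ with $\operatorname{End}(\mathbf1)=\RR$.

We give it the symmetry $x\otimes y\mapsto y\otimes x$, without signs. This map is motivated because the K\"unneth projectors are, and it is unitary by \eqref{eq:prod}. The form $\beta\colon X\otimes X\to\mathbf1$ and its inverse are motivated, so each object is its own dual. With this symmetry, the categorical trace of $f$ is $\varphi\tr(f)$.

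Complexify $\mathcal C_\RR$, extend $\dagger$ antilinearly, and add direct sums and images of orthogonal projections. The trace form is positive definite. Hence the result is a rigid symmetric tensor $C^*$-category $\mathcal C$, and it is even. Let $\omega$ be a functor as above, and put
\[
H_\infty(X)=\omega(X,L).
\]
The identity of $H(X)$ gives a transitive system of isomorphisms between the spaces obtained for different $L$. We use it to identify them, so only the inner product depends on $L$. The K\"unneth projectors define the grading. For disconnected $X$ we take direct sums.

\emph{The axioms.} Inverse and direct images, cup product, integration, cycle classes and $\Lambda$ are motivated correspondences. They act on $H_\infty$, and every identity between them in $\ell$-adic cohomology remains true. The K\"unneth formula holds because $\omega$ is a tensor functor. Hence $H_\infty$ is a Weil cohomology and satisfies hard Lefschetz.

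The functor $\omega$ preserves traces. Applied to the K\"unneth projectors, this gives the equality of Betti numbers. If $Y$ is a smooth hyperplane section of $X$ and $i\le\dim Y$, then the restriction $H^i_\infty(X)\to H^i_\infty(Y)$ is injective, by hard Lefschetz. For $i<\dim Y$ it is bijective, by the equality of Betti numbers. This proves (ii).

\emph{The conjugation.} Let $\langle\ ,\ \rangle$ be the inner product of $\omega(X,L)$, linear in the first variable. Define the antilinear bijection $J$ by
\begin{equation}\label{eq:J}
\langle x,y\rangle=\beta(x,Jy)=\int_Xx\cdot*Jy .
\end{equation}
For a morphism $f$ of $\mathcal C_\RR$, the map $f^\dagger$ is the adjoint of $f$ both for $\langle\ ,\ \rangle$ and for $\beta$. Hence $J$ commutes with all morphisms of $\mathcal C_\RR$. In particular it preserves degrees and does not depend on $L$.

Both forms are compatible with tensor products. So $J_{X\times Y}=J_X\otimes J_Y$, and $J$ is complex conjugation for a point. It follows that $J$ is multiplicative, commutes with inverse and direct images, and fixes cycle classes. It also follows that $\beta(Jx,Jy)=\overline{\beta(x,y)}$. Thus, for $x,y$ of degree $i$,
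\[
\beta(x,Jy)=\overline{\langle y,x\rangle}=\overline{\beta(y,Jx)}=\beta(Jy,J^2x)=(-1)^i\beta(J^2x,Jy).
\]
Hence $J^2=(-1)^i$, which completes (i). Finally, for primitive $x$, the number in (iii) equals $(n-i)!\,\langle x,x\rangle$.
\end{proof}

Serre's argument for K\"ahler manifolds \cite{Se} now applies over $k$.

\begin{corollary}
Let $f\colon X\to X$ be a morphism with $f^*L=qL$, where $L$ is ample and $q>0$. Then $q^{-i/2}f^*$ is unitary on $H^i_\infty(X)$. In particular, if $X$ is defined over a finite field, its Frobenius endomorphism acts semisimply on $H_\infty(X)$.
\end{corollary}

\begin{proof}
The maps $q^{-i/2}f^*$ form a ring endomorphism that fixes $L$, preserves $\int_X$ and commutes with $J$. So it commutes with $*$ and preserves \eqref{eq:J}.
\end{proof}

\section{Arithmetic intersection theory at the finite places}

Let $\mathcal X$ be a projective strictly semistable scheme of relative dimension $n$ over a discrete valuation ring with residue field $k$. Let $L$ be a relatively ample class. Let $Y_i$ be the components of the special fiber, and put $Y_I=\bigcap_{i\in I}Y_i$.

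The passage from the Hodge--Riemann relations on the $Y_I$ to the results below follows the method of \cite{Sa}, \cite{GN}, \cite{BGS2}, \cite{Ku2} and \cite{Zh}. We give direct proofs.

\subsection{Harmonic forms and Green currents}\

\nnpar{Forms and currents.} For $r\ge1$ put $C^r=\bigoplus_{|I|=r}H_\infty(Y_I)$. It is a Hilbert space and an $\slt$-module, with $L^\dagger=\Lambda$. Let $\rho\colon C^r\to C^{r+1}$ be the alternating sum of the restriction maps. Let $\gamma=\rho^t\colon C^{r+1}\to C^r$ be the alternating sum of the Gysin maps. Then $\rho^2=0$ and $\gamma^2=0$. The divisor $\sum Y_i$ is principal, so the self-intersection formula gives the usual relation
\[
\rho\gamma+\gamma\rho=0\qquad\text{on }C^r,\ r\ge2 .
\]

Following \cite{BGS1}, the \emph{closed forms} are the elements of $Z=\Ker(\rho|_{C^1})$, and the \emph{currents} are the elements of the dual space $C^1/\Img\gamma$. We put
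\[
B=\ddc=-\gamma\rho\colon C^1\longrightarrow C^1 .
\]
If $z$ is a cycle supported on the special fiber, viewed in $C^1$, then $Bz$ is the family of its restrictions from $\mathcal X$ to the $Y_i$. We have $\rho B=0$, $B\gamma=0$, $B^2=0$ and $B^t=B$.

The operators $\rho$, $\gamma$ and $B$ commute with $L$, and they raise the weight by $1$, $1$ and $2$. If $v$ is a highest weight vector of weight $1$ (resp. $2$) in an $\slt$-module, then $wv=-\Lambda v$ (resp. $wv=\frac12\Lambda^2v$). Recall that $*=(-1)^{d(d+1)/2}w$ in degree $d$. The map $\rho$ preserves the degree, while $\gamma$ and $B$ raise it by $2$. This gives the K\"ahler identities
\begin{equation}\label{eq:kahler}
\gamma^\dagger=-[\Lambda,\rho],\qquad\rho^\dagger=[\Lambda,\gamma],\qquad B^\dagger=-\tfrac12[\Lambda,[\Lambda,B]] .
\end{equation}

\nnpar{The Hodge decomposition.} We call $\mathcal H=Z\cap\Ker\gamma^\dagger$ the space of \emph{harmonic forms}.

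\begin{theorem}\label{thm:hodge}
\begin{enumerate}
\item[(i)] We have $Z=\mathcal H\oplus\Img\ddc$. The space $\mathcal H$ is stable under $L$, $\Lambda$ and $J$. Hence it satisfies hard Lefschetz and the Hodge--Riemann relations.
\item[(ii)] For $e\ge0$, the operator $L^e$ maps the part of degree $n+1-e$ of $\Img\ddc$ isomorphically onto its part of degree $n+1+e$.
\item[(iii)] Let $\alpha=\ddc g\ne0$ have degree $d=n+1-e$, with $e\ge0$ and $L^{e+1}\alpha=0$. Then
\[
(-1)^{d(d+1)/2}\sum_i\int_{Y_i}L^e\alpha\cdot Jg>0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $T=[\Lambda,B]$. As in lemma \ref{lem:div}, $T^\dagger=T$ and $[L,T]=2B$. Applying $[\Lambda,\cdot\,]$ twice to $B^2=0$ and using \eqref{eq:kahler}, we get
\[
TB+BT=0,\qquad T^2=BB^\dagger+B^\dagger B=:\Delta .
\]
So $\Delta$ commutes with $B$ and $L$. Being self-adjoint, it commutes with $B^\dagger$, $\Lambda$ and $*$. Therefore its eigenspaces are also orthogonal for the Poincar\'e pairing.

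For $\alpha\in Z$, the identities \eqref{eq:kahler} give
\begin{equation}\label{eq:T}
\gamma^\dagger\alpha=\rho\Lambda\alpha,\qquad T\alpha=-B\Lambda\alpha=\gamma\gamma^\dagger\alpha .
\end{equation}
Hence $\mathcal H=Z\cap\Ker\Delta$, and this space is stable under $L$, $\Lambda$ and $J$. Since $\Img B\subset Z\subset\Ker B=\Ker\Delta\oplus\Img B$, we obtain (i).

For (ii) and (iii) we may work on an eigenspace $\Delta=\lambda^2$, with $\lambda>0$. It is the orthogonal sum of the images of $B$ and $B^\dagger$ on it. By \eqref{eq:T}, $T=\lambda$ on the first. Since $T$ anticommutes with $B^\dagger$, we have $T=-\lambda$ on the second. Thus $[B,B^\dagger]=\lambda T$. From \eqref{eq:kahler} we also get $[L,B^\dagger]=-T$. It follows that
\[
L'=L+\lambda^{-1}B,\qquad\Lambda'=\Lambda+\lambda^{-1}B^\dagger,\qquad h'=h-\lambda^{-1}T
\]
form an $\slt$-triple that commutes with $B$ and $B^\dagger$. On $\Img B$ we have $L'=L$ and $h'=h-1$. This proves (ii).

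Since $B^t=B$, the number in (iii) does not depend on the choice of $g$. We take $g=\lambda^{-2}B^\dagger\alpha$. The form $\alpha$ is primitive of weight $-e$ for the new triple, and hence so is $g$. As $B^\dagger g=0$, we get $\Lambda g=0$. Moreover, since $B^2=0$,
\[
L^{e+1}g=(L'-\lambda^{-1}B)^{e+1}g=-\frac{e+1}{\lambda}\,L^e\alpha .
\]
Now (iii) is theorem \ref{thm:A} (iii) for the primitive class $g$, which has degree $d-2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:B}]
Let $g\in C^1$ be the class of $z$, and put $\alpha=\ddc g$, $d=2q$ and $e=n+1-2q$. We have $Jg=g$. By the hypothesis and theorem \ref{thm:A} (ii), $L^{e+1}\alpha=0$. By the projection formula,
\[
\deg(L^e\cdot z\cdot z)=\sum_i\int_{Y_i}L^e\alpha\cdot g .
\]
This number is zero if $\alpha=0$. Otherwise it has sign $(-1)^q$, by theorem \ref{thm:hodge} (iii).
\end{proof}

\nnpar{Green currents.} For a cycle $y$ on the generic fiber, let $\delta_y\in Z$ be the family of the restrictions to the $Y_i$ of its Zariski closure. Theorem \ref{thm:hodge} (i) gives at once the following analogue of Arakelov's normalization.

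\begin{corollary}
For every cycle $y$ on the generic fiber, there is a unique $g_y\in C^1$, orthogonal to $\Ker\ddc$, such that $\ddc g_y+\delta_y$ is harmonic. It satisfies $Jg_y=g_y$. \hfill$\square$
\end{corollary}

\subsection{The monodromy operator}\

Let $V_{r-1}$ be the space of homogeneous polynomials of degree $r-1$ in two variables $x,y$. Put
\[
K=\bigoplus_{r\ge1}C^r\otimes V_{r-1},\qquad d=\rho\otimes x+\gamma\otimes\partial_y,\qquad N=1\otimes x\partial_y .
\]
Then $d^2=0$, and $d$ commutes with $L$ and $N$. For $a+b=r-1$, we give a class of degree $i$ in $C^r$, tensored with $x^ay^b/b!$, the total degree $i+a+b$ and the weight $i+2b$.

Up to the customary choice of signs, $(K,d,N)$ is the first page of the weight spectral sequence of Rapoport and Zink \cite{RZ} with its monodromy operator, formed with $H_\infty$ in place of $\ell$-adic cohomology. We denote by $\mathrm{Gr}_jH^m_{\lim}$ its cohomology in total degree $m$ and weight $j$.

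\begin{theorem}\label{thm:mono}
For all $m$ and all $s\ge0$, the map
\[
N^s\colon\mathrm{Gr}_{m+s}H^m_{\lim}\longrightarrow\mathrm{Gr}_{m-s}H^m_{\lim}
\]
is an isomorphism.
\end{theorem}

\begin{proof}
Give the polynomials the inner product for which $x^\dagger=\partial_x$ and $y^\dagger=\partial_y$. The pairs $(L,\Lambda)$ and $(N,N^\dagger)$ define an action of $\slt\times\slt$ on $K$, and $d$ is a highest weight vector of weight $(1,1)$ in $\operatorname{End}K$. So the submodule generated by $d$ is a quotient of $V_1\boxtimes V_1$. It contains $d^\dagger$, because \eqref{eq:kahler} gives
\[
d^\dagger=\rho^\dagger\otimes\partial_x+\gamma^\dagger\otimes y=-[\Lambda,[N^\dagger,d]] .
\]

The anticommutator defines an equivariant map from
\[
\operatorname{Sym}^2(V_1\boxtimes V_1)=(V_2\boxtimes V_2)\oplus(V_0\boxtimes V_0)
\]
to $\operatorname{End}K$. It kills the first summand, since $d^2=0$. Hence the Laplacian $dd^\dagger+d^\dagger d$ commutes with $\slt\times\slt$. Its kernel, which is the cohomology of $K$, is therefore a submodule. The theorem is the Lefschetz property for the second factor.
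\end{proof}

\end{document}
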